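\documentclass[10pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\FF}{\mathscr F}
\newcommand{\CR}{\mathcal R}
\newcommand{\CK}{\mathcal K}
\newcommand{\CI}{\mathcal I}
\newcommand{\CW}{\mathcal W}
\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}
\newcommand{\PPi}{\boldsymbol\Pi}
\newcommand{\bT}{\mathbf T}
\newcommand{\bH}{\mathbf H}
\newcommand{\bF}{\mathbf F}
\newcommand{\sk}{\mathsf k}
\newcommand{\spp}{\mathsf p}
\newcommand{\sn}{\mathsf n}
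\newcommand{\sT}{\mathsf T}
\newcommand{\sW}{\mathsf W}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\la}{\lessapprox}
\newcommand{\dual}[1]{\langle #1\rangle}

\begin{document}

\title{Densities on Path Space for Singular Stochastic\\ Partial Differential Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the whole trajectory of finitely many spatial averages of the solution to a singular stochastic PDE with additive noise. The drift of this trajectory is typically not a function of time, so Girsanov's theorem does not apply to it. We prove that its law nevertheless has a density with respect to an explicit Gaussian measure on path space. The result covers every subcritical semilinear heat system with additive space-time white noise in dimension $d\ge2$, the KPZ equation, and the $\Phi^4$ equation in the full subcritical regime. For $\Phi^4_3$ the Gaussian measure is Wiener measure. For KPZ it is the law of a Brownian motion plus an independent fractional Brownian motion of Hurst index $3/4$, which is singular to Wiener measure. The proof rests on a Clark--Ocone formula for modelled distributions and on a criterion for absolute continuity of Volterra processes with random kernels.
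\end{abstract}

\section{Introduction}

We consider systems of singular stochastic partial differential equations (SPDEs) of the form
\begin{equation}\label{eq:spde}
\partial_t u=\Delta u+F(u,\nabla u)+\xi ,
\end{equation}
where $u$ is an $\R^m$-valued distribution on $\R_+\times\T^d$. The noise $\xi$ is either space-time white noise, or white noise smoothed by a non-anticipative kernel of order $\kappa\in(0,1)$, see Section~\ref{sec:noise}. In the white case we set $\kappa=0$. By $u$ we always mean the renormalized solution provided by the theory of regularity structures \cite{H14,BHZ,CH,BCCH}, and $T_*$ denotes its time of existence. We fix smooth functions $\phi_1,\dots,\phi_n$, orthonormal in $L^2(\T^d;\R^m)$, and study the process
\begin{equation}\label{eq:Y}
Y_t=\big(\dual{u(t),\phi_1},\dots,\dual{u(t),\phi_n}\big).
\end{equation}

The existence of densities for singular SPDEs was first shown for the generalized parabolic Anderson model \cite{CFG} and for $\Phi^4_3$ \cite{GL}. Sch\"onbauer \cite{Sch} then proved Malliavin differentiability for general subcritical equations and deduced the existence of densities for a class of them. These results rely on the Bouleau--Hirsch criterion and concern finitely many real observables. They give no information on events that involve a continuum of times, such as whether $Y$ ever visits a given set.

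In infinite dimensions Gaussian measures take the place of Lebesgue measure. The known results mostly concern the law of $u(t)$ at one fixed time. This law is equivalent to a Gaussian measure for certain equations of Burgers and Navier--Stokes type \cite{MS,MRS,CHT}. For $\Phi^4_3$, and for a large class of other equations, it is singular to the law of the linearized equation \cite{BG,HKN}.

The purpose of this article is to show that the \emph{path} of $Y$ has a density with respect to a Gaussian measure, and to identify that measure. For white noise one has $Y=B+A$, where $B$ is a Brownian motion and $A$ is the integrated drift. The difficulty is that $A$ is not absolutely continuous. The leading term of its increment over a time $h$ has size $h\sqrt{\log(1/h)}$ for $\Phi^4_3$, size $h^{3/4}$ for KPZ (compare \cite{GJ}), and size close to $h^{1/2}$ for equations close to criticality. Moreover, $A$ is not Gaussian, depends on $B$, and may explode in finite time.

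Our hypotheses involve two exponents that can be read off from $F$. Let
\[
\chi=\frac d2-1-\kappa ,
\]
so that the solution of the linear equation has regularity just below $-\chi$. We label the argument $\partial^ku_i$ of $F$ by $a=(i,k)$ and write $|a|=|k|\in\{0,1\}$. For a multiset $\sn$ of labels, $D^{\sn}F$ denotes the corresponding derivative of $F$. We set
\begin{equation}\label{eq:gain}
g(\sn)=2+\chi-\sum_{a\in\sn}(\chi+|a|),
\end{equation}
\[
\gamma=1\wedge\inf\{g(\sn):D^{\sn}F\not\equiv0\},\qquad
\gamma_*=1\wedge\inf\{g(\sn):D^{\sn}F\text{ is not constant}\}.
\]
Thus $\gamma$ measures how much more regular the nonlinearity is than the noise. The exponent $\gamma_*\ge\gamma$ measures the same for those terms of its expansion whose coefficients depend on the solution.

\begin{assumption}\label{ass:main}
The function $F$ is smooth, and polynomial in the arguments with $\chi+|a|\ge0$. The equation is subcritical, that is, $\gamma>0$. The initial condition is as in the black box theorem of \cite[Sec.~2]{BCCH} and is measurable with respect to the underlying white noise before time $0$.
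\end{assumption}

\begin{assumption}\label{ass:gain}
One has $\gamma+\gamma_*>1$. If $d=1$, one also has $\gamma>1/4$.
\end{assumption}

\subsection{Main Results}

Let $f_0$ be the stationary random distribution formed by those terms of the perturbative expansion of $F(u,\nabla u)$ that have constant coefficients and are at most one derivative more regular than $\xi$. It is a finite sum of renormalized trees, written out in \eqref{eq:f0}.

\begin{theorem}\label{thm:main}
Under Assumptions \ref{ass:main} and \ref{ass:gain}, let $Z$ be the centred Gaussian process with the same covariance as
\[
t\mapsto\Big(\int_0^t\dual{\xi(s)+f_0(s),\phi_l}\,ds\Big)_{l\le n}.
\]
Then for all $0<T_0<T$ the law of $(Y_t)_{t\in[T_0,T]}$, restricted to the event $\{T<T_*\}$, is absolutely continuous with respect to the law of $(Z_t)_{t\in[T_0,T]}$ on $C([T_0,T];\R^n)$.

If $\gamma>1/2$, the same holds with $f_0$ omitted. For white noise, $Z$ is then a standard Brownian motion.
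\end{theorem}

The process $Z$ is non-degenerate, so the theorem contains a finite-dimensional statement.

\begin{corollary}\label{cor:fd}
Under the same assumptions, let $\mu_1,\dots,\mu_N$ be linearly independent $\R^n$-valued measures on $[T_0,T]$. Then the law of $(\int Y\cdot d\mu_j)_{j\le N}$, restricted to $\{T<T_*\}$, has a Lebesgue density.
\end{corollary}

In contrast with the density theorem of \cite{Sch}, the nonlinearity may depend on $\nabla u$, and no condition on the counterterms is needed for systems. The next statement describes the scope of Assumption~\ref{ass:gain} and shows that its first inequality has to be strict.

\begin{proposition}\label{prop:scope}
Let $\xi$ be white noise and let Assumption~\ref{ass:main} hold. If $d\ge2$, then Assumption~\ref{ass:gain} holds automatically. If $d=1$, it holds if and only if the second derivatives of $F$ with respect to $\partial_xu$ are constant. There is a system in $d=1$ with $\gamma=\gamma_*=1/2$ for which the law of $Y$ is not absolutely continuous with respect to any Gaussian measure.
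\end{proposition}

For instance, Theorem~\ref{thm:main} applies to coupled KPZ equations and to the stochastic Yang--Mills--Higgs equation with DeTurck term in three dimensions \cite{CCHS}.

\begin{remark}
We do not claim that the density is positive, except in one case of Theorem~\ref{thm:kpz}. The restriction to additive noise is natural, since for multiplicative noise the quadratic variation of $Y$ is in general random.
\end{remark}

\subsection{Application: The $\Phi^4$ and KPZ Equations}

For $F(u)=-u^3$ and $0\le\chi<1$ one has $\gamma=1\wedge(2-2\chi)$ and $\gamma_*=1$. Hence Theorem~\ref{thm:main} applies on $\T^4$ for every $\kappa\in(0,1)$, however close the equation is to criticality.

For $\Phi^4_3$ one has $\gamma=1$, and $T_*=\infty$ by \cite{MW}. Finitely many Fourier modes of $\Phi^4_3$ therefore have every almost sure path property of Brownian motion on $[T_0,T]$. For example, two modes almost surely never vanish at the same positive time. It also follows that $Y$ solves a closed It\^o equation in its own filtration, with unit diffusion matrix and a path-dependent drift that is almost surely square integrable.

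The KPZ equation has $\gamma=1/2$. It shows that the condition $\gamma>1/2$ in Theorem~\ref{thm:main} cannot be weakened.

\begin{theorem}\label{thm:kpz}
Let $u$ solve $\partial_tu=\partial_x^2u+(\partial_xu)^2+\xi$ on $\T$, with white noise and deterministic initial condition. Then the law of $(Y_t)_{t\in[T_0,T]}$ is absolutely continuous with respect to that of
\[
B+c\,B^{3/4},\qquad c^2=\frac{2}{3\sqrt{2\pi}} .
\]
Here $B$ and $B^{3/4}$ are independent, and consist of $n$ independent standard Brownian motions and fractional Brownian motions of Hurst index $3/4$, respectively. The law of $Y-Y_{T_0}$ is singular to Wiener measure, and no component of $Y$ is a semimartingale, even in its own filtration. For the mean height $Y=\int u\,dx$, the laws of $Y$ and $B+cB^{3/4}$ on $[T_0,T]$ are equivalent.
\end{theorem}

\subsection{Outline of the paper}

Section~\ref{sec:setting} fixes the notation. In Section~\ref{sec:trunc} we decompose renormalized trees into pieces of short range joined by smooth kernels. These pieces play the role of the effective force in the flow equation approach \cite{Duch}. We deduce that the conditional expectation of a tree given the past is smooth in the future.

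In Section~\ref{sec:CO} we prove a Clark--Ocone formula for adapted modelled distributions, a class that also appears in \cite{HP}. For white noise it gives
\[
\dot Y_t=\dot B_t+\int^t\dual{k(t,s),\xi(ds)}+R_t ,
\]
with $R$ square integrable and $k$ adapted but singular on the diagonal. Because of the spatial averaging, the scalar products $\dual{k(t,s),\phi_l}$ and $\dual{k(t,s),k(t',s)}$ are close to deterministic quantities.

In Section~\ref{sec:density} we show that this is enough for absolute continuity. We reveal part of $B$ ahead of time and merge it with the singular stochastic integral. Since orthogonal martingales add in variance, the error made is quadratic in $k$, and this error is regular enough for Girsanov's theorem. The resulting criterion, Theorem~\ref{thm:criterion}, is a nonlinear version of Cheridito's theorem that $B+B^H$ is equivalent to $B$ for $H>3/4$ \cite{Che}. See \cite{BN,CCK} for Gaussian extensions of that theorem and \cite{CDM} for statistical results with random volatility. Its proof uses the triangular factorization of \cite{GK}, familiar from the representation in \cite{Hit}, and a coupling of martingales related to the one in \cite{EMZ}. Proposition~\ref{prop:scope} is proved in Appendix~\ref{sec:app}.

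\section{Setting and Notation}\label{sec:setting}

\subsection{General Conventions on Notation}

We write $z=(t,x)$ and $|z|=\sqrt{|t|}+|x|$, and $|\beta|$ is the parabolic degree of a multi-index. Fields on $\T^d=(\R/\mathbb Z)^d$ are viewed as periodic fields on $\R^d$. A test function $\psi$, rescaled parabolically by $\lambda$ with its integral preserved and centred at $z$, is denoted by $\psi^\lambda_z$. All estimates are uniform over bounded subsets of space-time. We put $\bar\lambda=\lambda(1+\log_+(1/\lambda))$.

The norm of $L^p(\Omega)$ is $\|\cdot\|_p$, and bounds in this norm are claimed for all $p<\infty$. We write $a\la b$ if $a\le C_\epsilon\lambda^{-\epsilon}b$ for every $\epsilon>0$, where $\lambda$ is the smallest length scale in the statement. As usual, the analytic bounds of the theory hold after lowering the degree of the noise by an arbitrarily small amount. This loss is absorbed by $\la$, and we suppress it. Assumptions \ref{ass:main} and \ref{ass:gain} are in force until the end of Section~\ref{sec:density}.

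\subsection{Kernels and Driving Noises}\label{sec:noise}

Let $G$ be the heat kernel, and let $\theta$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We use the truncation
\[
K(t,x)=G(t,x)\,\theta(8t)\,\theta\big(|x|/(\sqrt t\,|\log t|)\big).
\]
Then $G-K$ is smooth, and $K(\lambda^2,x)=0$ unless $|x|\lesssim\bar\lambda$.

Let $\zeta$ be an $\R^m$-valued white noise on $\R\times\T^d$, with completed filtration $(\FF_t)$. We set $\xi=\Theta*\zeta$, where $\Theta=\delta$ if $\kappa=0$ and $\Theta=t^{\kappa/2-1}K/\Gamma(\kappa/2)$ otherwise. Thus $\Theta$ is a truncation of $(\partial_t-\Delta)^{-\kappa/2}$. The kernel $K_0=K*\Theta$ is regularizing of order $2+\kappa$. For smooth $\phi$,
\begin{equation}\label{eq:K0}
K(h,\cdot)*\phi\quad\text{and}\quad h^{-\kappa/2}K_0(h,\cdot)*\phi\quad\text{are smooth up to }h=0 .
\end{equation}
The degree of the noise is $\alpha=\kappa-(d+2)/2=-2-\chi$.

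\subsection{Regularity Structures}

\subsubsection{Trees}

By a \emph{tree} we mean a symbol $X^\beta\prod_j\CI_{a_j}(\sigma_j)$ in which each $\sigma_j$ is either the noise symbol $\Xi$ or again a tree. For $a=(i,k)$, the symbol $\CI_a$ stands for convolution with $\partial^kK$ in the $i$-th component. Symbols $\CI_a(X^\beta)$ are not set to zero. A factor $\CI_a(\Xi)$ is regarded as a single edge and is called a \emph{leaf}. The vertices at which products are taken are called \emph{nodes}.

A node $v$ carries a monomial $X^{\beta_v}$ and the multiset $\sn_v$ of labels of the edges leaving it. Counting edges shows that the degree of a tree is
\[
|\tau|=\alpha+g(\tau),\qquad g(\tau)=\sum_v\big(g(\sn_v)+|\beta_v|\big).
\]
We call $g(\tau)$ its \emph{gain}. Let $V$ be the sector spanned by the trees with $D^{\sn_v}F\not\equiv0$ at every node. Let $\CT_0$ be the finite set of trees in $V$ with $g(\tau)\le1$ and with $D^{\sn_v}F$ constant at every node. These trees carry no monomials. Let $V_*$ be the span of all other trees of $V$.

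\begin{lemma}\label{lem:trees}
Every tree in $V$ has gain at least $\gamma$. Every tree in $V_*$ has gain at least $\gamma_*$, and gain larger than $1$ if it has two or more nodes. Removing at least one branch from a tree of $V$, and adding arbitrary monomials, gives a tree of $V_*$.
\end{lemma}
\begin{proof}
Each node contributes at least $\gamma$ to the gain. A tree of $V_*$ with gain at most $1$ has a node where $D^{\sn_v}F$ is not constant. That node contributes at least $\gamma_*$, and $\gamma+\gamma_*>1$. Finally, if a derivative of $D^{\sn}F$ does not vanish identically, then $D^{\sn}F$ is not constant.
\end{proof}

For a label $a$, let $\partial_a\colon V\to V$ be the derivation for the tree product that maps the leaf $\CI_a(\Xi)$ to $1$ and annihilates all other factors. It raises degrees by $\chi+|a|$. It commutes with the structure group, because that group fixes $\Xi$ and maps $\CI_b(\sigma)$, $\sigma\in V$, into $\CI_b(V)$ up to a polynomial.

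\subsubsection{Models}

Let $\zeta^\varepsilon$ be a non-anticipative mollification of $\zeta$. The BPHZ lift of $\Theta*\zeta^\varepsilon$ is $\PPi^\varepsilon=(\ell_\varepsilon\otimes\PPi^\varepsilon_{\rm can})\Delta^-$, where $\ell_\varepsilon$ is a deterministic character \cite{BHZ}. By \cite{CH} (see also \cite{HS}) the associated models converge, with all moments, to a stationary model $(\Pi,\Gamma)$. In particular,
\begin{equation}\label{eq:model}
\|\Pi_z\sigma(\psi_z^\lambda)\|_p\la\lambda^{|\sigma|},\qquad
\|(\Gamma_{zz'}\sigma)_{\sigma'}\|_p\la|z-z'|^{|\sigma|-|\sigma'|}.
\end{equation}
One has $\Pi_z=\PPi\Lambda_z$, where $\Lambda_z$ is an $\FF_t$-measurable element of the structure group. The components of all these objects lie in a finite Wiener chaos.

We use nothing about $\ell_\varepsilon$ except this convergence and the fact that it vanishes on the symbols $X^\beta\Xi$. Our results therefore also hold for other choices of finite counterterms.

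\subsubsection{Modelled Distributions}

We write $\CR$ for reconstruction and $\CK$ for abstract integration against $K$, and use the reconstruction, multiplication and Schauder theorems \cite[Thms.~3.10, 4.7, 5.12]{H14}. Unless stated otherwise, modelled distributions have a fixed generic order $\varrho>4$.

We say that $\bH$ has \emph{size $A$ at scale $r$} if there is a random constant $C$ with $\|C\|_p\la A$ such that, for $|z-z'|\le r$,
\begin{equation}\label{eq:size}
|\bH(z)_\sigma|\le Cr^{-|\sigma|},\qquad
|(\bH(z)-\Gamma_{zz'}\bH(z'))_\sigma|\le Cr^{-\varrho}|z-z'|^{\varrho-|\sigma|}.
\end{equation}
We allow $\bH$ to be defined only before a stopping time $\sT$. It is \emph{adapted} if $\mathbf 1_{t<\sT}\bH(t,x)$ is $\FF_t$-measurable.

\subsection{Singular SPDEs}

By \cite{BCCH}, the nonlinearity lifts on $(0,T_*)\times\T^d$ to a modelled distribution $\bF$ of any prescribed order, and
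\[
(\partial_t-\Delta)u=\xi+\CR\bF .
\]
Since all kernels are non-anticipative, $\bF$ is adapted. By the coherence property \cite[Sec.~3]{BCCH}, the coefficient of a tree in $\bF(z)$ is, up to a symmetry factor, a product over its nodes of components of $\partial^{\beta_v}D^{\sn_v}F$, evaluated at the polynomial part of the solution. Hence the components of $\bF$ take values in $V$, and the coefficient of $\tau\in\CT_0$ is a deterministic vector $c_\tau\in\R^m$. We define
\begin{equation}\label{eq:f0}
f_0=\sum_{\tau\in\CT_0}c_\tau\PPi\tau .
\end{equation}

\subsection{Gaussian Measure Theory}

We freely use the Clark--Ocone formula and the equivalence of moments on a finite Wiener chaos. We also need the following facts.
\begin{itemize}
\item[(G1)] Let $(B,W)$ be a cylindrical Wiener process in some filtration, and let $R$ be adapted with $\int_0^T|R|^2<\infty$ almost surely. Then the law of $(B+\int_0^\cdot R,W)$ is absolutely continuous with respect to that of $(B,W)$. This follows from Girsanov's theorem by stopping.
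\item[(G2)] Under any Gaussian measure, a non-zero polynomial $Q$ of degree at most $2$ satisfies $\mathbb P(|Q|\le\epsilon\|Q\|_2)\le C\epsilon^{1/2}$ \cite{CW}. Under any centred Gaussian measure, a non-zero seminorm $N$ satisfies $\mathbb P(N\le\epsilon\,\E N)\le C\epsilon$ \cite{LO}. The constants are universal.
\item[(G3)] For $c\ne0$, the process $B+cB^{3/4}$ is not a semimartingale in its own filtration \cite{Che}.
\end{itemize}

\section{Truncation and Conditioning of Models}\label{sec:trunc}

\subsection{Renormalized Trees with Smooth Insertions}

Let $\tau\in V$ be a tree without monomials, and let $\varphi=(\varphi_v)$ be a family of smooth functions indexed by its nodes. Let $L$ be a pair of kernels that differs from $(K,K_0)$ by smooth compactly supported functions. The first kernel is used on inner edges and the second on leaves. We write $L_e$ for the kernel of the edge $e$, including the derivative prescribed by its label. Define
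\begin{equation}\label{eq:W}
\CW^\varepsilon_\tau(L,\varphi)=\sum_{A,\beta}\frac{\ell_\varepsilon(A,\beta)}{\beta!}\,
\mathcal C^\varepsilon_{\tau/A}(\partial^\beta L,\partial^\beta\varphi),
\end{equation}
with the following notation.
\begin{itemize}
\item $A$ runs over families of disjoint subtrees of $\tau$. The map $\beta$ assigns a multi-index to each node of $A$, and to each edge that leaves such a node without belonging to $A$.
\item $\ell_\varepsilon(A,\beta)$ is the value of $\ell_\varepsilon$ on $A$, where each node is decorated with the sum of its own multi-index and those of the edges leaving it.
\item $\mathcal C^\varepsilon_{\tau/A}$ is the classical evaluation of the contracted tree. An inner edge acts by convolution with $\partial^{\beta_e}L_e$, a leaf contributes $\partial^{\beta_e}L_e*\zeta^\varepsilon$, and each node $v$ of $\tau$ contributes the factor $\partial^{\beta_v}\varphi_v$.
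\end{itemize}

If $L=(K,K_0)$ and the $\varphi_v$ are polynomials, then \eqref{eq:W} is the formula of \cite{BHZ} for $\PPi^\varepsilon\tau^\varphi$, where $\tau^\varphi$ is $\tau$ decorated by $\varphi$. Leaves may be treated as single edges here. Indeed, a subtree that contains the kernel of a leaf but not its noise has degree at least $\alpha+g(\emptyset)+\gamma=\gamma>0$.

\begin{lemma}\label{lem:resum}
Let $L=L'+S$ with $S$ smooth and compactly supported. Then
\begin{equation}\label{eq:resum}
\CW^\varepsilon_\tau(L,\varphi)=\sum_\sigma\CW^\varepsilon_\sigma(L',\varphi^\sigma),\qquad
\varphi_v^\sigma=\varphi_v\prod_e S_e*\CW^\varepsilon_{\tau_e}(L,\varphi).
\end{equation}
The sum runs over the subtrees $\sigma$ containing the root, and the product over the edges outside $\sigma$ that leave $v$. Here $\tau_e$ is the branch above $e$, and $\CW^\varepsilon_{\tau_e}$ means $\zeta^\varepsilon$ if $e$ is a leaf.
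\end{lemma}
\begin{proof}
In \eqref{eq:W}, write $L_e=L'_e+S_e$ on every edge outside $A$ and expand. Sort the terms by the largest subtree $\sigma$ that contains the root and no edge carrying $S$. Each member of $A$ lies either in $\sigma$ or in one of the branches $\tau_e$. As $\ell_\varepsilon$ is multiplicative, the sum over each branch gives $\CW^\varepsilon_{\tau_e}(L,\varphi)$. At a node $v$ of $\sigma$, the value $\ell_\varepsilon(A,\beta)$ depends on the multi-indices of $v$ and of the edges leaving $\sigma$ at $v$ only through their sum. By the Leibniz rule these derivatives combine into derivatives of $\varphi_v^\sigma$.
\end{proof}

To pass to the limit $\varepsilon\to0$ we define modelled distributions recursively by
\[
\bT_\tau(L,\varphi)=\varphi_{\rm root}\prod_e\big(\CK_e+(L_e-K_e)*\CR\big)\bT_{\tau_e}(L,\varphi).
\]
The product runs over the edges leaving the root, and smooth functions are identified with their Taylor lifts. For a leaf the factor is $\CK_e\Xi+(L_e-K_e)*\zeta$. The orders of the intermediate objects are taken large enough. For dyadic $r\le1$ let $K^r$ be the pair $\theta(t/r^2)(K,K_0)$, so that $K^1=(K,K_0)$.

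\begin{lemma}\label{lem:T}
For the mollified model one has $\CW^\varepsilon_\tau(L,\varphi)=\CR\bT_\tau(L,\varphi)$. Hence $\CW^\varepsilon_\tau$ converges to a limit $\CW_\tau$ given by the same formula. Moreover, there is an $M$ such that $\bT_\tau(K^r,\varphi)$ has size
\[
r^{|\tau|}\prod_v\max_{|\beta|\le M}r^{|\beta|}\|\partial^\beta\varphi_v\|_\infty
\]
at scale $r$.
\end{lemma}
\begin{proof}
Let first $L=K^1$ and let $\varphi$ be polynomial. Then $\bT_\tau(z)$ is the truncation of $\Lambda_z^{-1}\tau^\varphi$. This follows by induction: $\Lambda_z$ is multiplicative, while $\CK(\Lambda_\cdot^{-1}\sigma)(z)$ and $\Lambda_z^{-1}\CI\sigma$ differ by a polynomial and have the same image $K*\PPi\sigma$ under $\Pi_z$. This proves the identity for polynomial $\varphi$, and it extends to smooth $\varphi$ by density. By its definition $\bT$ also satisfies \eqref{eq:resum}. Taking $L'=K^1$, we obtain the identity for all $L$ by induction on $\tau$.

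We turn to the bound. Sizes multiply under products. It remains to show that if $\bH$ has size $1$ at scale $r$, then $\CK^r\bH=\CK\bH-(K-K^r)*\CR\bH$ has size $r^2$. Its non-polynomial coefficients are those of $\bH$. With $P_\beta=\sum_{|\sigma|+2\le|\beta|}\bH(z)_\sigma\Pi_z\sigma$, the coefficient of $X^\beta/\beta!$ is
\[
\partial^\beta K^r*(\CR\bH-P_\beta)(z)-\partial^\beta(K-K^r)*P_\beta(z).
\]
Decompose both kernels dyadically. The first sum runs over scales below $\bar r$ and has positive exponents. The second runs over scales above $r$ and has non-positive exponents. Both are therefore $\la r^{2-|\beta|}$.

For the increments near a point $z_0$ we may replace $\bH$ by $\omega\bH$, where $\omega$ is a cutoff, smooth at scale $r$, that equals $1$ within distance $C\bar r$ of $z_0$. The usual $\mathcal D^\varrho$ norm of $\omega\bH$ is $\la r^{-\varrho}$. By the Schauder theorem, so is the $\mathcal D^{\varrho+2}$ norm of $\CK(\omega\bH)$. Finally, $|\partial^\beta(K-K^r)*\CR(\omega\bH)|\la r^{2-|\beta|}$ by the reconstruction theorem. These two bounds give the second inequality in \eqref{eq:size}. Leaves are treated in the same way, with $\zeta$ and $K_0$ in place of $\CR\bH$ and $K$.
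\end{proof}

We abbreviate $\bT^r_\tau=\bT_\tau(K^r,1)$ and $X^r_\tau=\CR\bT_\tau^r$. Both are stationary and adapted, and $X^1_\tau=\PPi\tau$. By Lemma~\ref{lem:trees},
\begin{equation}\label{eq:Tstar}
\bT^r_\tau(z)-\tau\in V_* .
\end{equation}
From \eqref{eq:W} and the support of the kernels we obtain the following \emph{range property}. For deterministic $\varphi$, the field $\CW_\tau(K^r,\varphi)$ at $(t,x)$ depends only on the noise at points $(t-\lambda^2,y)$ with
\begin{equation}\label{eq:range}
0\le\lambda\lesssim r,\qquad|x-y|\lesssim\bar\lambda .
\end{equation}

\subsection{Smoothness of Conditional Expectations}

\begin{lemma}\label{lem:smooth}
Let $Z=\CW_\tau(K^r,\varphi)$ with $\varphi$ polynomial. Then $\E[Z|\FF_s]$ is a smooth function on $\{t>s\}$. For $\lambda\le r$ and $t-s\ge\lambda^2/8$,
\[
\|\partial^\beta\E[Z|\FF_s](z)\|_p\la\lambda^{-C_0-|\beta|},
\]
where $C_0$ does not depend on $\beta$.
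\end{lemma}
\begin{proof}
Let $\mu=c\lambda$ with $c$ small, and apply \eqref{eq:resum} repeatedly with $S=K^r-K^\mu$. We obtain a sum over sets of cut edges. Removing the cut edges splits $\tau$ into clusters, where the noise at the end of a cut leaf counts as a cluster with one vertex.

A cluster $\sigma$ defines a random distribution $D_\sigma$ in the positions of its nodes by
\[
D_\sigma\Big(\bigotimes_v\varphi_v\Big)=\int\CW_\sigma(K^\mu,\varphi).
\]
By Lemma~\ref{lem:T} and an expansion in Fourier series, $D_\sigma$ has a fixed finite order, and its local norm is $\lesssim\mu^{-C}$ in $L^p(\Omega)$. The family $(D_\sigma)$ is jointly stationary.

Let $\psi$ be supported within distance $\mu$ of $z$. We localize the time of the root of each cluster by a partition of unity of mesh $\mu^2$. Then $Z(\psi)$ becomes a sum of $O(\mu^{-C})$ terms
\[
\Big(\bigotimes_\sigma D_\sigma\Big)\big(\psi(z_{\rm root})\,\Phi\big),
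\]
where $\Phi$ is a product of kernels $S_e$, polynomials and cutoffs. It satisfies $|\partial^\beta\Phi|\lesssim\mu^{-C-|\beta|}$.

In each term, \eqref{eq:range} shows that every cluster depends only on the noise in a time window of length $O(\mu^2)$. If $c$ is small, there is a time $s'>s$ that lies before the window of the root cluster and outside all other windows. Let $\mathcal A$ be the set of clusters whose windows lie after $s'$. These clusters are independent of $\FF_s$ and of the other clusters. Under $\E[\,\cdot\,|\FF_s]$ we may therefore replace $\bigotimes_{\sigma\in\mathcal A}D_\sigma$ by its expectation.

This expectation is invariant under simultaneous translations of all vertices in $\mathcal A$. Let $\partial_{\mathcal A}$ denote the generators of these translations. As the root belongs to $\mathcal A$, we may replace $(\partial^\beta\psi)\Phi$ by $\pm\psi\,\partial_{\mathcal A}^\beta\Phi$. Hence
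\[
\|\E[Z(\partial^\beta\psi)|\FF_s]\|_p\lesssim\mu^{-C-|\beta|}\|\psi\|_{C^{M'}},
\]
with $C$ and $M'$ independent of $\beta$. The claim follows by Sobolev embedding at scale $\mu$.
\end{proof}

\section{The Clark--Ocone Kernel}\label{sec:CO}

\subsection{The Kernel of a Tree}

Let $Z$ be $\PPi\sigma$ or $X^r_\tau$. For $t>s$ we write $\spp[Z](z;s)=\E[Z|\FF_s](z)$. By Lemma~\ref{lem:smooth}, the Clark--Ocone formula and Sobolev embedding in $z$, there is a predictable $\R^m$-valued kernel $\sk[Z](z;s,y)$, smooth in $z$ for $t>s$, such that
\begin{equation}\label{eq:pk}
\spp[Z](z;s')-\spp[Z](z;s)=\int_s^{s'}\dual{\sk[Z](z;s'',\cdot),\zeta(ds'')},\qquad s<s'<t .
\end{equation}
By \eqref{eq:range}, $\sk[Z](z;t-\lambda^2,y)=0$ unless $|x-y|\lesssim\bar\lambda$.

We extend $\spp$ and $\sk$ by linearity to combinations of such $Z$ with random coefficients. Then \eqref{eq:pk} remains true if the coefficients are $\FF_s$-measurable. This applies to $\Pi_{z_0}\sigma=\PPi\Lambda_{z_0}\sigma$ when $t_0\le s$. Bounds on $\sk$ are understood for almost every $(s,y)$.

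\begin{lemma}\label{lem:k}
Let $z_0=(s,x_0)$, $t-s=\lambda^2$ and $|x-x_0|\lesssim\bar\lambda$. Consider either
\[
Z_{z_0}=\Pi_{z_0}\sigma,\quad b=\lambda^{|\sigma|},\qquad\text{or}\qquad
Z_{z_0}=X^r_\tau-\Pi_{z_0}\bT^r_\tau(z_0),\quad b=r^{|\tau|}(\lambda/r)^\varrho ,
\]
where $\lambda\le r$ in the second case. Then
\begin{equation}\label{eq:kbound}
\|\partial_z^\beta\spp[Z_{z_0}](z;s)\|_p\la b\,\lambda^{-|\beta|},\qquad
\|\partial_z^\beta\sk[Z_{z_0}](z;s,y)\|_p\la b\,\lambda^{-|\beta|-(d+2)/2}.
\end{equation}
\end{lemma}
\begin{proof}
Let $s'\ge s$ with $t-s'\ge\lambda^2/4$, and put $P=\spp[Z_{z_0}](\cdot\,;s')$. Take a mollifier $\psi$ whose moments of order $1$ to $N$ vanish, and let $\mu=c\lambda^{1+\epsilon}$. Conditional expectation is a contraction. Hence \eqref{eq:model}, or the reconstruction theorem in the second case, gives
\[
\|\partial^\beta P(\psi_z^\mu)\|_p\la b\,\lambda^{-|\beta|-C\epsilon},
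\]
with $C$ independent of $N$. By Lemma~\ref{lem:smooth} and Taylor's formula, $\partial^\beta P(\psi_z^\mu)$ differs from $\partial^\beta P(z)$ by $\la\lambda^{\epsilon N-C_0-|\beta|}$. Choosing $\epsilon$ small and then $N$ large yields
\begin{equation}\label{eq:Pbound}
\|\partial^\beta\spp[Z_{z_0}](z;s')\|_p\la b\,\lambda^{-|\beta|}.
\end{equation}
The case $s'=s$ is the first claim.

For the second claim let
\[
Q=[\lambda^2/2,2\lambda^2]\times B(0,C\bar\lambda),\qquad Q'=[0,\lambda^2/4]\times B(0,\lambda).
\]
By \eqref{eq:pk}, It\^o's isometry and \eqref{eq:Pbound}, the integral over $z'\in Q'$ of $\|\partial^\beta\sk[Z_0](z;z')\|_2^2$ is $\la b^2\lambda^{-2|\beta|}$, uniformly over $z\in Q+Q'$. Therefore the average of
\[
\|\partial^\beta\sk[Z_0](z'+w;z')\|_p^2
\]
over $(z',w)\in Q'\times Q$ is $\la b^2\lambda^{-2|\beta|-d-2}$.

In the first case, the same bound holds with $Z_0$ replaced by $Z_{z'}=\Pi_0\Gamma_{0z'}\sigma$, by \eqref{eq:model} and H\"older's inequality. After this replacement the quantity does not depend on $z'$, by stationarity. Sobolev embedding in $w$ now gives \eqref{eq:kbound} for $x_0=y$. A further change of base point gives it for general $x_0$. The second case follows in the same way from the first one and the identity
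\[
Z_{z'}=Z_0+\Pi_{z'}\big(\Gamma_{z'0}\bT^r_\tau(0)-\bT^r_\tau(z')\big).\qedhere
\]
\end{proof}

Since $|\sigma|-(d+2)/2=g(\sigma)+\kappa-(d+2)$, the kernels are integrable in $z$ up to the diagonal. The next lemma shows that the diagonal itself carries nothing.

\begin{lemma}\label{lem:diag}
For $\sigma\in V$ and any test function $\psi$, the Clark--Ocone integrand of $\PPi\sigma(\psi)$ at $(s,y)$ is $\int_{t>s}\psi(z)\,\sk[\PPi\sigma](z;s,y)\,dz$.
\end{lemma}
\begin{proof}
Write $\psi$ as a sum of $O(\lambda^{-d-2})$ pieces $\psi_i$ supported in parabolic cubes of side $\lambda$. The formula holds for $\psi_i$ as long as $s$ precedes its support. The part of the integrand of $\PPi\sigma(\psi_i)$ at later times is supported within distance $C\bar\lambda$ of the cube. Its squared $L^2$ norm is at most $\|\PPi\sigma(\psi_i)\|_2^2\la\lambda^{2(d+2+\alpha+\gamma)}$. These parts overlap only polylogarithmically often, so their sum has squared norm $\la\lambda^{2(\gamma+\kappa)}$. Now let $\lambda\to0$.
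\end{proof}

For trees with one node the kernel is explicit. Shifting $\zeta$ by a smooth function $h$ adds $\partial^kK_0*h_i$ to each leaf with label $(i,k)$. By the proof of Lemma~\ref{lem:resum}, the derivative of $\PPi\sigma$ in the direction $h$ is therefore $\sum_{a=(i,k)}(\partial^kK_0*h_i)\,\PPi\partial_a\sigma$. Since $\partial_a$ commutes with $\Lambda_{z_0}$, we obtain for such trees
\begin{equation}\label{eq:onenode}
\sk[\Pi_{z_0}\sigma](z;s,y)_i=\sum_{|k|\le1}\partial^kK_0(t-s,x-y)\,\spp[\Pi_{z_0}\partial_{(i,k)}\sigma](z;s).
\end{equation}

\subsection{Representation of Modelled Distributions}

Let $\bH$ be an adapted $V$-valued modelled distribution, defined before a stopping time $\sT$. For $z=(t,x)$ and $s<t$ we set
\[
\spp_{\bH}(z;s)=\mathbf 1_{s<\sT}\,\spp[\Pi_{(s,x)}\bH(s,x)](z;s),\qquad
\sk_{\bH}(z;s,y)=\mathbf 1_{s<\sT}\,\sk[\Pi_{(s,x)}\bH(s,x)](z;s,y).
\]

\begin{proposition}\label{prop:CO}
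Suppose that $\bH$ has order $\varrho>2$ and size $A$ at scale $r$.
\begin{enumerate}
\item[(i)] For $j\in\{0,1\}$, uniformly over $s<s'<t$ with $t-s\lesssim r^2$,
\[
\Big\|\mathbf 1_{s'<\sT}\,\partial_t^j\Big(\spp_{\bH}(z;s')-\spp_{\bH}(z;s)-\int_s^{s'}\dual{\sk_{\bH}(z;s'',\cdot),\zeta(ds'')}\Big)\Big\|_p\la Ar^{-2j}.
\]
\item[(ii)] If $r=1$ and $\bH$ vanishes for $t\le0$, then, as distributions on $\{t<\sT\}$,
\[
\CR\bH(z)=\int_0^t\dual{\sk_{\bH}(z;s,\cdot),\zeta(ds)}+R(z),
\]
where $R$ is adapted, and $R$ and $\partial_tR$ are almost surely locally square integrable.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Assume first that $t-s=\lambda^2$ and $t-s'\ge\lambda^2/4$. Put
\[
\delta(s'')=\bH(s'',x)-\Gamma_{(s'',x)(s,x)}\bH(s,x).
\]
Apply \eqref{eq:pk} to $\Pi_{(s,x)}\bH(s,x)$. On $\{s'<\sT\}$ the bracket in (i) then equals
\[
\spp[\Pi_{(s',x)}\delta(s')](z;s')-\int_s^{s'}\mathbf 1_{s''<\sT}\dual{\sk[\Pi_{(s'',x)}\delta(s'')](z;s'',\cdot),\zeta(ds'')}.
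\]
By \eqref{eq:size}, \eqref{eq:kbound} and Burkholder's inequality, its $j$-th time derivative is $\la A(\lambda/r)^\varrho\lambda^{-2j}$. For general $s'$ we split $[s,s']$ dyadically according to the distance from $t$. The resulting sum converges because $\varrho>2$.

(ii) Define $R$ by the stated identity. Let $\psi$ be a mollifier supported in $[1,2]\times B(0,1)$, and write $\dot\psi=\partial_t\psi^\lambda_{z_0}$ and $H_0=\Pi_{z_0}\bH(z_0)$. We work on the event $\{t_0+C\lambda^2<\sT\}$. By the local form of the reconstruction theorem \cite[Lem.~6.7]{H14}, $\CR\bH(\dot\psi)$ differs from $H_0(\dot\psi)$ by $\la\lambda^{\varrho-2}$. By Lemma~\ref{lem:diag},
\[
H_0(\dot\psi)=\int\dot\psi(z)\,\spp[H_0](z;t_0)\,dz+\int_{t_0}^\infty\Big\langle\int_{t>s}\dot\psi(z)\,\sk[H_0](z;s,\cdot)\,dz,\zeta(ds)\Big\rangle .
\]
By \eqref{eq:size} and \eqref{eq:kbound}, replacing $\spp[H_0]$ and $\sk[H_0]$ by $\spp_{\bH}$ and $\sk_{\bH}$ again costs $\la\lambda^{\varrho-2}$ in $L^2(\Omega)$. Up to these errors,
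\[
R(\dot\psi)=\int\dot\psi(z)\Big(\spp_{\bH}(z;t_0)-\int_0^{t_0}\dual{\sk_{\bH}(z;s,\cdot),\zeta(ds)}\Big)dz .
\]
Integrating by parts in $t$ and using (i), we find that $R(\dot\psi)$, restricted to our event, is bounded in $L^2(\Omega)$ uniformly in $\lambda$ and $z_0$. Integrate over $z_0$ and let $\lambda\to0$. By Fatou's lemma, $\partial_tR$ is locally square integrable. So is $R$, since it vanishes at negative times.
\end{proof}

\subsection{Spatial Averages}

By a \emph{bump at scale $r$} we mean a function $\omega$ on $\T^d$ whose support has diameter $O(r)$ and which satisfies $|\partial^\beta\omega|\lesssim r^{-|\beta|}$. We write
\[
k^\omega_{\bH}(t,s,y)=\int\omega(x)\,\sk_{\bH}(t,x;s,y)\,dx .
\]

\begin{lemma}\label{lem:avg}
There is a $\bar\gamma>1$ with the following property. Let $\bH$ be adapted, with values in $V_*$ and of size $Ar^\alpha$ at scale $r$. Let $\omega$ be a bump at scale $r$ and let $\phi$ be smooth. Then for $t-s=\lambda^2\le r^2$ and $j\in\{0,1\}$,
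\begin{align}
\|\partial_t^jk^\omega_{\bH}(t,s,y)\|_p&\la A\,\lambda^{\kappa-2-2j}(\lambda/r)^{\gamma_*},\label{eq:avg1}\\
\|\partial_t^j\dual{k^\omega_{\bH}(t,s,\cdot),\phi}\|_p&\la Ar^d\,\lambda^{\kappa-2-2j}(\lambda/r)^{\bar\gamma}.\label{eq:avg2}
\end{align}
\end{lemma}
\begin{proof}
By \eqref{eq:kbound}, the contribution of a tree $\sigma$ satisfies both bounds with the exponent $g(\sigma)$. By Lemma~\ref{lem:trees} this proves \eqref{eq:avg1}. It also proves \eqref{eq:avg2} for the trees with at least two nodes.

By \eqref{eq:onenode}, the contribution of a tree with one node to $\dual{k^\omega_{\bH},\phi}$ is the sum over $a=(i,k)$ of
\[
J_a(\sigma)=\mathbf 1_{s<\sT}\int\omega(x)\,\big(K_0(t-s,\cdot)*\partial^k\phi_i\big)(x)\,\bH(s,x)_\sigma\,\spp[\Pi_{(s,x)}\partial_a\sigma](t,x;s)\,dx .
\]
This expression makes sense for every tree. By \eqref{eq:K0} and \eqref{eq:kbound},
\begin{equation}\label{eq:J}
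\|\partial_t^jJ_a(\sigma)\|_p\la Ar^d\,\lambda^{\kappa-2-2j+|a|}(\lambda/r)^{g(\sigma)}.
\end{equation}
The terms with $|a|=1$ therefore satisfy \eqref{eq:avg2}. So do the terms $J_a(\sigma)$ for trees with several nodes, which we may thus add to the sum. It remains to bound, for $|a|=0$,
\[
\sum_\sigma J_a(\sigma)=\lambda^\kappa\int\tilde\omega(x)\,\spp_{\partial_a\bH}(t,x;s)\,dx ,
\]
where $\tilde\omega$ is a bump at scale $r$ that depends smoothly on $t-s$.

The modelled distribution $\partial_a\bH$ has order $\varrho+\chi>2$ and size $Ar^{-2}$. Its trees have degree at least $\gamma_*-2$. We apply Proposition~\ref{prop:CO}(i) to it, between the times $t-r^2$ and $s$. After integration against $\tilde\omega$, the initial term and the error term are $\la Ar^{d-2-2j}$.

Consider the part of the stochastic integral where the distance to $t$ is of order $\mu^2$, with $\lambda\le\mu\le r$. Its integrand is $\la Ar^{-2}(\mu/r)^{\gamma_*-2}\mu^{d/2-1-2j}$, and is supported on a set of volume $\la\mu^2r^d$. This part is therefore
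\[
\la Ar^d\mu^{-2-2j}(\mu/r)^{\gamma_*+d/2}.
\]
Summing over dyadic $\mu$ gives \eqref{eq:avg2} with the exponent $2\wedge(\gamma_*+d/2)$. This exceeds $1$, because $2\gamma_*\ge\gamma+\gamma_*>1$.
\end{proof}

The trees of $\CT_0$ are too large to satisfy these bounds. We show that their fluctuations are nevertheless small. Set
\[
\nu=(\gamma_*-\gamma)\wedge\frac d2 ,
\]
so that $2\gamma+\nu>1$ by Assumption~\ref{ass:gain}. For $\tau\in\CT_0$ let $k_\tau(t,s,y)$ be the integral of $\sk[\PPi\tau](t,x;s,y)$ against a fixed smooth function of $x$. For a random variable $U$ we write $\{U\}=U-\E U$.

\begin{proposition}\label{prop:conc}
After decreasing $\bar\gamma>1$ if necessary, the following holds. For $\tau,\tau'\in\CT_0$, smooth $\phi$, $j,j'\in\{0,1\}$ and $t-s=\lambda^2\ge t'-s=\lambda'^2$,
\begin{align}
\|\partial_t^jk_\tau(t,s,y)\|_p&\la\lambda^{\kappa-2-2j+\gamma},\label{eq:c1}\\
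\|\{\dual{\partial_t^jk_\tau(t,s),\phi}\}\|_p&\la\lambda^{\kappa-2-2j+\bar\gamma},\label{eq:c2}\\
\|\{\dual{\partial_t^jk_\tau(t,s),\partial_{t'}^{j'}k_{\tau'}(t',s)}\}\|_p&\la\lambda^{\kappa-2-2j+\gamma+\nu}\,\lambda'^{\,\kappa-2-2j'+\gamma}.\label{eq:c3}
\end{align}
\end{proposition}
\begin{proof}
We may assume that $\lambda\le1$, and we omit the factors $\lambda^{\kappa-2-2j}$ and $\lambda'^{\,\kappa-2-2j'}$. Let $r_0\in[\lambda,2\lambda)$ be dyadic. We decompose
\[
\PPi\tau=X^{r_0}_\tau+\sum_{r_0<r\le1}\big(X^r_\tau-X^{r/2}_\tau\big),
\]
and correspondingly $k_\tau=\sum_{r\ge r_0}k^r_\tau$.

For $r>r_0$ the summand is the reconstruction of $\bH=\bT_\tau^r-\bT_\tau^{r/2}$. By Lemma~\ref{lem:T} and \eqref{eq:Tstar}, $\bH$ satisfies the hypotheses of Lemma~\ref{lem:avg} with $A=r^{g(\tau)}$. By the second case of Lemma~\ref{lem:k}, the kernel $\sk[X^r_\tau-X_\tau^{r/2}]$ differs from $\sk_{\bH}$ by a term that is bounded like the contribution of a tree of gain $\varrho-\alpha>1$. Hence this kernel also satisfies \eqref{eq:avg1} and \eqref{eq:avg2}. For $r=r_0$ these bounds follow directly from Lemma~\ref{lem:k}, since $\lambda$ and $r$ are comparable. In particular,
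\[
\|k^r_\tau(t,s,y)\|_p\la r^\gamma(\lambda/r)^{\gamma_*}\le\lambda^\gamma(\lambda/r)^\nu ,
\]
which gives \eqref{eq:c1}.

By \eqref{eq:range}, the values of $k^r_\tau\cdot k^{r'}_{\tau'}$ at points $y$ that are further apart than $C\,\overline{r\vee r'}$ are independent. The standard deviation of $\dual{k^r_\tau,k^{r'}_{\tau'}}$ is therefore
\[
\la(r\vee r')^{d/2}\,\lambda^\gamma(\lambda/r)^\nu\,\lambda'^\gamma(\lambda'/r')^\nu\le\lambda^{\gamma+\nu}\lambda'^\gamma .
\]
By the equivalence of moments this proves \eqref{eq:c3}.

For \eqref{eq:c2}, split the smooth function of $x$ into $O(r^{-d})$ bumps at scale $r$. Bumps further apart than $C\bar r$ give independent contributions. By \eqref{eq:avg2}, the standard deviation of $\dual{k^r_\tau,\phi}$ is $\la r^{g(\tau)+d/2}(\lambda/r)^{\bar\gamma}$. This is sufficient when $g(\tau)+d/2>1$.

Otherwise $d=1$ and $g(\tau)\le1/2$. Then $\tau$ has only one node, since $\gamma>1/4$. It has no leaf with $|a|=0$, since such a leaf would give $g(\tau)\ge\gamma-\chi>1/2$. In this case \eqref{eq:c2} follows from \eqref{eq:J} with $\bH=\bT^1_\tau$, $r=1$ and $|a|=1$.
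\end{proof}

\section{Density of Solutions on Path Space}\label{sec:density}

\subsection{A Criterion for Absolute Continuity}

This subsection does not involve regularity structures. Let $B$ be a Brownian motion in $\R^n$ and let $W$ be an independent cylindrical Wiener process on a separable Hilbert space $\mathfrak h$. We work on $[0,T]$, in the filtration generated by $(B,W)$ and an independent initial $\sigma$-algebra. We consider processes with $Y_0=0$ and
\begin{equation}\label{eq:volterra}
\dot Y_t=\dot B_t+\int_0^ta(t,s)\,dB_s+\int_0^tb(t,s)\,dW_s+R_t .
\end{equation}
The kernels $a(t,s)\in\R^{n\times n}$ and $b(t,s)\colon\mathfrak h\to\R^n$ are jointly measurable and predictable in $s$. The process $R$ is adapted and almost surely square integrable. Equation \eqref{eq:volterra} is read in integrated form, with the integral in $t$ taken inside the stochastic integrals.

\begin{theorem}\label{thm:criterion}
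Let $\bar a(t-s)$ and $\bar b(t,s)$ be deterministic kernels, where $\bar b$ may act on a different Hilbert space. Suppose that there is a $\delta\in(0,1/2)$ such that, for $h=t-s\ge h'=t'-s>0$,
\begin{align}
\|b(t,s)\|_p+|\bar a(h)|+|\bar b(t,s)|&\lesssim h^{-1+\delta},\label{eq:H1}\\
\|a(t,s)-\bar a(h)\|_p&\lesssim h^{-1/2+\delta},\label{eq:H2}\\
\|b(t,s)b(t',s)^*-\bar b(t,s)\bar b(t',s)^*\|_p&\lesssim h^{-1/2}\,h'^{\,-1+\delta}.\label{eq:H3}
\end{align}
Then the law of $Y$ is absolutely continuous with respect to the law of the Gaussian process $\bar Y$ given by \eqref{eq:volterra} with kernels $\bar a,\bar b$ and with $R=0$.
\end{theorem}

For example, suppose that $a=0$ and $\|b(t,s)\|_p\lesssim(t-s)^{H-3/2}$ with $H>3/4$. Then the law of $Y$ is absolutely continuous with respect to Wiener measure, whatever the dependence of $b$ on $B$.

\begin{remark}\label{rem:dilate}
View the right hand side of \eqref{eq:H3} as a symmetric function of $h$ and $h'$. Each of the three right hand sides grows by at most a factor $v^{-1+\delta}$ when one time lag is multiplied by $v\in(0,1)$. The hypotheses are therefore stable under averaging the kernels over the lags $vh$, against deterministic weights that are bounded by a function $w_0(v)$ with $\int_0^1w_0(v)v^{-1+\delta}dv<\infty$.
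\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
\emph{Step 1: reduction to $a=\bar a=0$.} By \eqref{eq:H2}, the process $\int_0^t(a-\bar a)\,dB$ is bounded in $L^2(\Omega)$, so it can be included in $R$. The convolution operator $1+\bar a*$ is invertible on continuous paths. Its inverse is $1+\rho*$ with $|\rho(h)|\lesssim h^{-1+\delta}$. Applying this inverse to $Y$ and $\bar Y$ removes $\bar a$. By Remark~\ref{rem:dilate} it preserves \eqref{eq:H1} and \eqref{eq:H3}.

\emph{Step 2: revealing part of $B$ in advance.} Let $\eta=\delta/4$ and
\[
w(h)=c\,h^{-1/2+\eta}\,\mathbf 1_{0<h\le T},\qquad\int w^2=\frac12 .
\]
Let $\sW$ be a cylindrical Wiener process on $\mathfrak g=L^2([0,T];\R^n)$, indexed by $s\in[-T,T]$, and let $B^0$ be a Brownian motion in $\R^n$. We take them independent of each other, of $W$ and of the initial $\sigma$-algebra. For a cylindrical martingale $\sZ$ on $\mathfrak g$ define, component by component,
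\[
\CS_t(\sZ)=\int_{-T}^t\dual{\mathbf 1_{[0,t]}\,w(\cdot-s),d\sZ_s}.
\]
Then $\CS(\sW)$ has the law of a Brownian motion of variance $1/2$. We may therefore assume that $B=2^{-1/2}B^0+\CS(\sW)$.

From now on we use the larger filtration generated by $B^0$, $\sW$, $W$ and the initial $\sigma$-algebra. The process $B$ is adapted to it, though it is no longer a martingale. Hence $b$ and $R$ are still adapted, and the integral against $W$ is unchanged.

Let $m_s(t)=b(t,s)/w(t-s)$ for $0\le s<t$, and $m_s(t)=0$ otherwise. We view $m_s$ as an operator from $\mathfrak h$ to $\mathfrak g$. By \eqref{eq:H1}, its Hilbert--Schmidt norm has moments bounded uniformly in $s$. With $d\sZ_s=d\sW_s+m_s\,dW_s$ we have
\begin{equation}\label{eq:YZ}
Y=2^{-1/2}B^0+\CS(\sZ)+\int_0^\cdot R .
\end{equation}
The martingale $\sZ$ has covariation $(1+Q_s)\,ds$, where $Q_s=m_sm_s^*$. Objects with a bar are defined in the same way from $\bar b$.

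\emph{Step 3: triangular factorization.} We fix $s$ and drop it from the notation. Let $\Sigma(t)=\int_s^tm(t')^*m(t')\,dt'$, and let $L$ be the Volterra operator on $\mathfrak g$ with kernel
\[
L(t,t')=m(t)\big(1+\Sigma(t')\big)^{-1}m(t')^*,\qquad t'<t .
\]
Since $\int_s^{t'}(1+\Sigma)^{-1}\dot\Sigma(1+\Sigma)^{-1}=1-(1+\Sigma(t'))^{-1}$, we have
\[
(1+L)(1+L)^*=1+Q .
\]
The operator $1+L$ is invertible because $L$ is a Hilbert--Schmidt Volterra operator.

Let $Q_{[t]}$ be the compression of $Q$ to $L^2([s,t])$. The identity $(1+M^*M)^{-1}=1-M^*(1+MM^*)^{-1}M$ expresses $L$ in terms of $Q$ alone:
\[
L(t,t')=Q(t,t')-Q(t,\cdot)\big(1+Q_{[t']}\big)^{-1}Q(\cdot,t').
\]
The inverses have norm at most $1$. Write $|\cdot|_t$ for the norm of $L^2([s,t])$ and put $D=Q-\bar Q$. By the resolvent identity,
\[
|(L-\bar L)(t,\cdot)|_t\le\big(1+\|Q\|_{\rm HS}\big)\Big(|D(t,\cdot)|_t+|\bar Q(t,\cdot)|_t\,\|D_{[t]}\|_{\rm HS}\Big).
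\]
By \eqref{eq:H3}, $\|D(t,t')\|_p\lesssim h^{-\eta}h'^{\,-1/2+\delta-\eta}$ for $h'\le h$. In $L^p(\Omega)$ this gives $|D(t,\cdot)|_t\lesssim1$ and $\|D_{[t]}\|_{\rm HS}\lesssim h^{1/2}$. By \eqref{eq:H1}, $|\bar Q(t,\cdot)|_t\lesssim h^{-1/2}$. Consequently
\begin{equation}\label{eq:Lbound}
\sup_{s<t}\E\,|(L_s-\bar L_s)(t,\cdot)|_t^2<\infty .
\end{equation}

\emph{Step 4: coupling.} Define
\[
d\sW'_s=(1+L_s)^{-1}d\sZ_s,\qquad d\bar\sZ_s=(1+\bar L_s)\,d\sW'_s .
\]
By L\'evy's theorem, $(B^0,\sW')$ is a cylindrical Wiener process. The martingale $\bar\sZ$ is Gaussian with covariation $(1+\bar Q_s)\,ds$. Hence $2^{-1/2}B^0+\CS(\bar\sZ)$ has the law of $\bar Y$. By the stochastic Fubini theorem,
\[
\CS_t(\sZ)-\CS_t(\bar\sZ)=\int_0^tR',\qquad
R'_t=\int_0^tw(t-s)\,\dual{(L_s-\bar L_s)(t,\cdot),d\sW'_s}.
\]
The process $R'$ is adapted, and it is bounded in $L^2(\Omega)$ by \eqref{eq:Lbound}. Thus \eqref{eq:YZ} becomes
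\[
Y=2^{-1/2}\Big(B^0+\sqrt2\int_0^\cdot(R+R')\Big)+\CS(\bar\sZ).
\]
Since $\CS(\bar\sZ)$ is a function of $\sW'$, the claim follows from (G1).
\end{proof}

\subsection{Existence of Densities}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: localization.} Write $\phi=(\phi_l)_{l\le n}$. Let $\vartheta$ be a smooth function of time that vanishes for $t\le T_0/2$ and equals $1$ for $t\ge T_0$. Put
\[
\bH=\vartheta\Big(\bF-\sum_{\tau\in\CT_0}c_\tau\bT^1_\tau\Big).
\]
By \eqref{eq:Tstar}, the components of $\bH$ take values in $V_*$. Let $\sT$ be the minimum of $T_*$, $T+1$, and the first time at which the $\mathcal D^\varrho$ norm of $\bH$ up to that time exceeds $N$. The events $\{\sT>T\}$ increase to $\{T_*>T\}$ as $N\to\infty$. We may therefore fix $N$, and then $\bH$ has size $1$ at scale $1$ before $\sT$.

Let $Y^0_t=\int_0^t\dual{\xi+f_0,\phi}$ and $\tilde Y=Y^0+\vartheta(Y-Y^0)$. Then $\tilde Y_0=0$, and $\tilde Y=Y$ on $[T_0,T]$. Before $\sT$,
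\[
\partial_t\tilde Y=\dual{\xi+f_0+\CR\bH,\phi}+\vartheta\dual{u,\Delta\phi}+\dot\vartheta\,(Y-Y^0).
\]

\emph{Step 2: Volterra representation.} Let $B=\int\dual{\zeta,\phi}$. Choose $C_1\ge1$ such that $\xi$ and $f_0$ at positive times do not depend on the noise before $-C_1$. Let $I^{\kappa/2}$ be the Riemann--Liouville integral started at $-C_1$, with $I^0$ the identity. By Lemma~\ref{lem:diag} and Proposition~\ref{prop:CO}(ii), for $0<t<\sT$,
\begin{equation}\label{eq:rep}
\partial_t\tilde Y=I^{\kappa/2}\dot B+\int_{-C_1}^t\dual{k(t,s),\zeta(ds)}+R_t,\qquad k=k_\Theta+k_0+k^\phi_{\bH}.
\end{equation}
Here $k_0$ is the Clark--Ocone kernel of $\dual{f_0,\phi}$. The kernel $k_\Theta$ vanishes if $\kappa=0$, and otherwise
\[
k_\Theta=h^{\kappa/2-1}\big(K(h,\cdot)*\phi-\phi\big)/\Gamma(\kappa/2)=O(h^{\kappa/2}),\qquad h=t-s .
\]

The remainder $R$ is adapted, and it is locally H\"older continuous of every exponent below $1/2$. To see this, note that by \eqref{eq:avg1}, \eqref{eq:c1} and Kolmogorov's criterion, the primitives of the first two terms of \eqref{eq:rep} have this regularity. As $\vartheta$, $N$ and the test functions are arbitrary, $\dual{u,\phi'}-\int\dual{u,\Delta\phi'}$ has it on $(0,T_*)$ for every smooth $\phi'$. Since $u$ is locally a distribution of finite order, finitely many iterations of this fact show that $\dual{u,\phi'}$ has it too.

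We extend the right hand side of \eqref{eq:rep} to $[-C_1,0]$, with $R=\E\dual{f_0,\phi}$ there, and apply the inverse of $I^{\kappa/2}$. This gives a process
\[
\partial_t\hat Y=\dot B+\int_{-C_1}^t\dual{\hat k(t,s),\zeta(ds)}+\hat R_t ,
\]
from which $\tilde Y$ is recovered by a continuous linear map. Since $\kappa/2<1/2$, the process $\hat R$ is locally square integrable before $\sT$. After one more stopping, we may assume that it is square integrable and set it to zero from $\sT$ on. If $\kappa=0$, then $\hat k=k$. Otherwise, as functions of the lag $h$,
\begin{equation}\label{eq:RL}
\hat k(h)=\frac{h^{-\kappa/2}}{\Gamma(1-\kappa/2)}\int_0^1(1-v)^{-\kappa/2}\Big[\big(1-\tfrac\kappa2\big)k(vh)+vh\,k'(vh)\Big]dv .
\end{equation}

\emph{Step 3: verification of the criterion.} Let $k_1=k_\Theta+k_0$. We claim that for some $\delta>0$ and all $h'\le h$,
\begin{equation}\label{eq:three}
\begin{gathered}
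\|\hat k(h)\|_p+\|\hat k_1(h)\|_p\lesssim h^{-1+\delta},\qquad
\|\dual{\hat k(h),\phi}-\E\dual{\hat k_1(h),\phi}\|_p\lesssim h^{-1/2+\delta},\\
\|\dual{\hat k(h),\hat k(h')}-\E\dual{\hat k_1(h),\hat k_1(h')}\|_p\lesssim h^{-1/2}h'^{\,-1+\delta}.
\end{gathered}
\end{equation}
By \eqref{eq:RL} and Remark~\ref{rem:dilate}, it is enough to prove these bounds with $h^{j-\kappa/2}\partial_t^jk$ in place of $\hat k$, for $j\in\{0,1\}$, and likewise for $k_1$.

The first bound follows from \eqref{eq:avg1} and \eqref{eq:c1}. The second follows from \eqref{eq:avg2} and \eqref{eq:c2}. For the third, write $h=\lambda^2$ and $h'=\lambda'^2$. We use \eqref{eq:c3} for the product of two kernels $k_0$, and the Cauchy--Schwarz inequality for all products that involve $k_\Theta$ or $k_{\bH}^\phi$. Each term is
\[
\la\lambda^{-2+\gamma+\nu}\lambda'^{\,-2+\gamma}.
\]
This is sufficient because $2\gamma+\nu>1$.

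Let $W$ be the component of $\int\zeta$ orthogonal to $\phi_1,\dots,\phi_n$. Then $\hat Y$ has the form \eqref{eq:volterra} with $a=\dual{\hat k,\phi}$ and $b=\hat k-a\phi$. Set
\[
\bar a=\E\dual{\hat k_1,\phi},\qquad\bar b=\hat k_1-\bar a\phi .
\]
By stationarity, $\bar a$ depends only on the lag. We regard the components of $\bar b$ as deterministic vectors in the Hilbert space $L^2(\Omega\times\T^d;\R^m)$. With primes denoting evaluation at $h'$,
\[
bb'^*=\dual{\hat k,\hat k'}-aa'^*,\qquad\bar b\bar b'^*=\E\dual{\hat k_1,\hat k_1'}-\bar a\bar a'^* .
\]
Hence \eqref{eq:three} implies \eqref{eq:H1}--\eqref{eq:H3}, and Theorem~\ref{thm:criterion} applies.

Its Gaussian process $\bar Y$ has the same covariance as the primitive of $\dot B+\int\dual{\hat k_1,\zeta}$. The linear map that takes $\hat Y$ to $\tilde Y$ takes this primitive to $Y^0-\E Y^0$. It therefore takes $\bar Y$ to a process with the law of $Z$. This proves the first claim.

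If $\gamma>1/2$, then all trees of $\CT_0$ have one node. By \eqref{eq:onenode} and \eqref{eq:K0}, $\partial_t^j\E\dual{k_0,\phi}=O(h^{\kappa/2-j})$. By \eqref{eq:c1} and $2\gamma>1$, the product of two kernels $k_0$ satisfies the third bound in \eqref{eq:three} without centring. Hence \eqref{eq:three} also holds with $k_1=k_\Theta$, which proves the second claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fd}]
By the last two proofs, $\dot Z$ is the sum of $2^{-1/2}I^{\kappa/2}(1+\bar a*)\dot B^0$ and an independent process. A non-trivial linear combination of the integrals $\int Z\cdot d\mu_j$ has the form $\int\psi\cdot\dot Z$ with $\psi\in L^2$ non-zero. The adjoints of $I^{\kappa/2}$ and $1+\bar a*$ are injective, so this combination has positive variance. Thus $(\int Z\cdot d\mu_j)_j$ is a non-degenerate Gaussian vector.
\end{proof}

\subsection{The Case of the KPZ Equation}

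\begin{proof}[Proof of Theorem~\ref{thm:kpz}]
Here $T_*=\infty$ by \cite{H13}, $\gamma=1/2$ and $\gamma_*=1$. Writing $\CI'$ for the edge with a derivative, $\CT_0$ consists of $\tau_1=\CI'(\Xi)^2$, of gain $1/2$, and $\tau_2=\CI'(\Xi)\CI'(\tau_1)$, of gain $1$. We compute the expectations in \eqref{eq:three} up to the errors allowed there.

Neither tree changes when a function of time alone is added to the noise, so $\int\sk[\PPi\tau_i](z;s,y)\,dy=0$. In $\dual{k_0,\phi}$ we may thus replace $\phi(y)$ by $\phi(y)-\phi(x)$, which gains a factor $\bar\lambda$. It follows that we can take $\bar a=0$.

All trees occurring in $\bT^1_{\tau_2}$ have gain at least $1$. Hence the products involving $\tau_2$ satisfy the bound \eqref{eq:H3}. For $\tau_1$, formula \eqref{eq:onenode} gives
\[
\sk[\PPi\tau_1](z;s,y)=2\,\partial_xK(h,x-y)\,\E[\partial_xK*\zeta(z)\,|\,\FF_s].
\]
Up to bounded terms, the last factors at $z$ and $z'$ have covariance $\frac12G(h+h',x-x')$. Also up to bounded terms,
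\[
\int\partial_xK(h,x-y)\,\partial_xK(h',x'-y)\,dy=-\partial_x^2G(h+h',x-x').
\]
Up to an error $O((h+h')^{-1})$, the contribution of $\tau_1$ to $\E\dual{k_0(h),k_0(h')}$ is therefore
\[
2\int_\R|\partial_xG(h+h',x)|^2dx\;\mathrm{Id}=q\,(h+h')^{-3/2}\,\mathrm{Id},\qquad q=\frac1{4\sqrt{2\pi}} .
\]
This kernel is positive definite, so we can take it as $\bar b\bar b'^*$.

The derivative of the resulting Gaussian process is $\dot B$ plus an independent process with covariance
\[
q|t-t'|^{-1/2}-q(t+t'+2C_1)^{-1/2}.
\]
The subtracted term is the covariance of a process that is smooth on $[0,T]$. By the Cameron--Martin theorem, adding an independent copy of it does not change the measure class. The derivative of $B^{3/4}$ has covariance $\frac38|t-t'|^{-1/2}$. This proves the first claim, with $c^2=8q/3$.

By (G3), the law of $B+cB^{3/4}$ is not equivalent to Wiener measure. By the Feldman--H\'ajek theorem the two are singular, and the same then holds for the law of $Y-Y_{T_0}$.

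Let $U$ be one component of $B+cB^{3/4}$, taken relative to its value at $T_0$. By (G3) it is not a quasimartingale. So there are partitions $(t_i)$ of $[T_0,T]$ along which $\E\sum_i|e_i|\to\infty$, where $e_i$ is the conditional expectation of $U_{t_{i+1}}-U_{t_i}$ given the past of $U$. By (G2), $\sum_i|e_i|\to\infty$ in probability. The sums
\[
\sum_i\operatorname{sign}(e_i)\,(U_{t_{i+1}}-U_{t_i})
\]
differ from $\sum_i|e_i|$ by martingales that are bounded in $L^2$, so they also tend to infinity in probability. By absolute continuity, this remains true when these functionals of the path are evaluated on a component of $Y-Y_{T_0}$. That is impossible for a semimartingale.

Finally, let $\phi=1$. The gradient of $u$ does not depend on the spatial mean of the noise, so $Y$ is the sum of $B$ and an independent process. Its law is therefore quasi-invariant under shifts in $H^1$, which is also the Cameron--Martin space of $B+cB^{3/4}$. The set where the density is positive is then invariant under these shifts up to null sets. It has full measure by the Gaussian zero-one law.
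\end{proof}

\appendix

\section{The Borderline Case}\label{sec:app}

\begin{proof}[Proof of Proposition~\ref{prop:scope}]
For white noise all values of \eqref{eq:gain} lie in $\frac12\mathbb Z$, so $\gamma\ge1/2$. If $d=2$ they are integers, so $\gamma=1$. If $d\ge3$, removing a label from $\sn$ raises $g(\sn)$ by at least $\chi\ge1/2$, so $\gamma_*=1$. If $d=1$, subcriticality forces $F$ to be at most quadratic in $\partial_xu$. Among the multisets with $D^{\sn}F\not\equiv0$, one then has $g(\sn)=1/2$ exactly when $\sn$ consists of two gradient labels. This proves the first two claims.

For the last claim consider, on $\T$, the system
\[
\partial_tu=\partial_x^2u+f(w)(\partial_xv)^2+\xi_1,\qquad
\partial_tv=\partial_x^2v+\xi_2,\qquad
\partial_tw=\partial_x^2w+\xi_3 .
\]
Here $f$ is smooth and bounded, with zero set $[-1,1]$. We start from $u=w=0$ and take $\partial_xv$ stationary. For $Y=\int u\,dx$ there is a constant $c_0$ such that
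\[
\dot Y=\dot B+\int f(w)\big({:}(\partial_xv)^2{:}+c_0\big)\,dx ,
\]
where $B$, $v$ and $w$ are independent.

Let $\psi_{jk}$, $0\le k<2^j$, be the normalized Haar functions on $[1,2]$. Write $\int\psi_{jk}\,dY=b_{jk}+a_{jk}$ with $b_{jk}=\int\psi_{jk}\,dB$. Define a quadratic polynomial on path space by
\[
Q_J=\frac1J\sum_{j=1}^J2^{-j/2}\sum_k\Big(\Big(\int\psi_{jk}\,dY\Big)^2-1\Big).
\]
The covariance of ${:}(\partial_xv)^2{:}$ is $\frac12(G_{\rm per}-1)^2$, where $G_{\rm per}$ is the periodic heat kernel. Its integral over space is $q|t|^{-1/2}+O(1)$. Since $w$ is continuous, we have, uniformly in $k$,
\[
\E a_{jk}^2=2^{-j/2}\Big(c_1\int\E f\big(w(1+k2^{-j},x)\big)^2dx+o(1)\Big)
\]
with $c_1>0$. By the equivalence of moments given $w$, we also have $\|a_{jk}\|_4\lesssim2^{-j/4}$. As the $b_{jk}$ are independent standard Gaussians, independent of the $a_{jk}$, it follows that $Q_J$ is bounded in $L^2(\Omega)$ and that $\E Q_J$ has a positive limit.

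On the other hand, the event that $|w|\le1$ on $[1,2]\times\T$ has positive probability. On this event all $a_{jk}$ vanish, and $Q_J\to0$ by the law of large numbers.

Suppose that the law of $Y$ on $[1,2]$ were absolutely continuous with respect to a Gaussian measure $\mu$. Then $Q_J\to0$ on a set of positive $\mu$-measure. By (G2), $Q_J\to0$ in $L^2(\mu)$, and hence in probability under the law of $Y$. By uniform integrability $\E Q_J\to0$, which is a contradiction.
\end{proof}

\end{document}
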